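\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\mathbf h}
\newcommand{\jj}{\mathsf j}
\newcommand{\HH}{\mathsf H}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sR}{\mathsf R}
\newcommand{\sX}{\mathsf X}
\newcommand{\s}{\mathfrak s}
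\newcommand{\DD}{\mathscr D}
\newcommand{\EE}{\mathscr E}
\newcommand{\LL}{\mathscr L}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\osc}{osc}

\title[SBE from arbitrary initial data]{Stochastic Burgers Equation from Non-Attractive Zero-Range Processes with Arbitrary Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We derive the KPZ and stochastic Burgers equations on the torus from weakly asymmetric zero-range processes whose jump rates need not be monotone, starting from arbitrary configurations. For every sequence of initial configurations with a positive limiting density at which the flux has non-zero curvature, the recentered height function is tight at positive times, and each limit point is a Cole-Hopf solution started from a probability measure. We identify this measure for continuous initial heights, for approximations of an arbitrary measure, and for macroscopic steps, which produce the narrow wedge. The main tool is an approximate comparison principle that holds without attractiveness and whose error is controlled by the distance to equilibrium.
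\end{abstract}
\maketitle

\section{Introduction}
The weak universality conjecture for the Kardar-Parisi-Zhang (KPZ) equation \cite{KPZ} predicts that the height function of a weakly asymmetric particle system converges to the KPZ equation, and that its density fluctuations converge to the stochastic Burgers equation (SBE). On $\T=\R/\Z$, with $\xi$ a space-time white noise, these are
\begin{equation}\label{eq:kpz}
\partial_t\h=\tfrac12\alpha\Delta\h+\beta(\nabla\h)^2+\zeta\xi\qquad\text{and}\qquad\partial_t\mathbf u=\tfrac12\alpha\Delta\mathbf u+\beta\nabla(\mathbf u^2)+\zeta\nabla\xi .
\end{equation}
We take $\beta\neq0$ and set $\lambda=2\beta/\alpha$. The Cole-Hopf solutions are $\h=\lambda^{-1}\log\mathbf z$ and $\mathbf u=\nabla\h$, where $\mathbf z$ solves the stochastic heat equation (SHE)
\begin{equation}\label{eq:she}
\partial_t\mathbf z=\tfrac12\alpha\Delta\mathbf z+\lambda\zeta\mathbf z\xi .
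\end{equation}
Let $\mu$ be a probability measure on $\T$, possibly random but independent of $\xi$. We write $\mathbf z^\mu$ for the mild solution started from $\mu$. It is unique among solutions with $\mathbb E\|\mathbf z_t\|_{L^2}^2\le Ct^{-1/2}$ on bounded time intervals, and it is continuous and strictly positive for $t>0$; see \cite{BC,Mu}.

Three approaches to the conjecture are relevant here. Each restricts the model, the initial data, or both. Below, $N$ is the spatial scaling parameter.
\begin{itemize}
\item \emph{Microscopic Cole-Hopf transforms.} These are exact for ASEP \cite{G,BG} and for some other integrable models \cite{CST}. Approximate versions treat exclusion processes close to ASEP \cite{DT,Y22,Y24}. For a nonlinear symmetric part, the strongest results we know concern Ginzburg-Landau diffusions. On the torus, \cite{Y23} assumes initial relative entropy at most $N^{3/4-\gamma}$ and an a priori regularity bound. On the line and half-line, \cite{Y25,Y26} assume that the initial density with respect to equilibrium is bounded by a small power of $N$, and they reach the narrow wedge from specially prepared random data.
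\item \emph{Energy solutions} \cite{GJ,GJS,GP}. These cover zero-range processes, but only from initial laws of bounded relative entropy.
\item \emph{Comparison with equilibrium.} Yang \cite{Y18} treats zero-range processes whose initial height converges to a continuous function. The jump rate must be monotone, so that the basic coupling preserves the order of height functions.
\end{itemize}
We remove monotonicity from the last result, and we allow every initial configuration. The relative entropy may then be of order $N\log N$, and the height may oscillate on the scale $N^{1/2}$. As far as we know, no KPZ limit was previously available for a non-attractive, non-integrable zero-range process started from a deterministic configuration.

\begin{definition}\label{def:model}
Let $g:\Z_{\ge0}\to\R_{\ge0}$ satisfy $g(0)=0$, $g(k)>0$ for $k\ge1$, and
\[
{\sup}_k|g(k+1)-g(k)|<\infty,\qquad{\inf}_k\,(g(k+k_0)-g(k))>0\quad\text{for some }k_0 .
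\]
Thus $g(k)\asymp k$. We do not assume that $g$ is monotone; $g(k)=k+2\cdot\mathbf 1_{k\text{ odd}}$ is allowed. Fix $\mathfrak a\in\R$, and put $p=\frac12(1+\mathfrak aN^{-1/2})$ and $q=\frac12$. The process $\eta_t\in\Z_{\ge0}^{\T_N}$, where $\T_N=\Z/N\Z$, has generator
\[
\LL f(\eta)=N^2\sum_{x\in\T_N}g(\eta_x)\big\{p[f(\eta^{x,x+1})-f(\eta)]+q[f(\eta^{x,x-1})-f(\eta)]\big\}.
\]
Here $\eta^{x,y}$ is $\eta$ with one particle moved from $x$ to $y$. There are $N\sigma_N$ particles, and $\sigma_N\to\sigma\in(0,\infty)$.

For $\phi\ge0$, let $\E^\phi$ be expectation for the law on $\Z_{\ge0}$ with weights $\phi^k/g(k)!$, where $g(k)!=g(1)\cdots g(k)$. Its mean $\sR(\phi)$ is an analytic bijection of $[0,\infty)$ with $\sR'>0$. Let $\Phi=\sR^{-1}$, and let $\mathbf P_\rho$ be the product measure with $\phi=\Phi(\rho)$. The invariant measure $\nu$ is $\mathbf P_{\sigma_N}$ conditioned on the particle number. We set
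\[
\alpha=\Phi'(\sigma),\qquad\beta=-\tfrac14\mathfrak a\Phi''(\sigma),\qquad\zeta^2=\Phi(\sigma),\qquad\lambda_N=-\mathfrak a\Phi''(\sigma_N)/(2\Phi'(\sigma_N))\to\lambda,
\]
and \emph{we assume $\beta\ne0$}. If $\mathfrak a\neq0$ and $g$ is not linear, this excludes only a discrete set of $\sigma$.
\end{definition}

\subsection{Density Fluctuations and Height Function}
We observe the system along its characteristics.
\begin{definition}
Extend $\eta$ periodically to $\Z$. Define integers $\jj_{t,x}$ by $\jj_{0,0}=0$ and $\jj_{t,x}-\jj_{t,x-1}=\eta_{t,x}$, with the rule that $\jj_{t,x}$ decreases by one at a jump $x\to x+1$ and increases by one at a jump $x+1\to x$. Set
\[
c_N=\tfrac12\mathfrak aN^{1/2}\Phi'(\sigma_N),\qquad v_N=\tfrac12\mathfrak aN\Phi(\sigma_N)-\lambda^3\zeta^4/(24\alpha).
\]
The \emph{height function} is the $1$-periodic, piecewise linear function with
\[
\h^N_t(x/N-c_Nt)=N^{-1/2}(\jj_{t,x}-\sigma_Nx)+v_Nt .
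\]
The \emph{density fluctuation field} is $\mathbf Y^N_t(\varphi)=N^{-1/2}\sum_{x\in\T_N}(\eta_{t,x}-\sigma_N)\varphi(x/N-c_Nt)$.
\end{definition}
We write $\Rightarrow$ for convergence in law in $\DD([\epsilon,T],\mathscr C(\T))$ for all $0<\epsilon<T$. By summation by parts, if $\h^N-\mathsf m_N\Rightarrow\h$ for some constants $\mathsf m_N$, random or not, then $\mathbf Y^N$ converges to $\nabla\h$. So each theorem below is also a theorem about the SBE.

\subsection{Main Results}
Initial configurations are deterministic; random ones are handled by conditioning. The main theorem of \cite{Y18} gives convergence of $\mathbf Y^N$ when $g$ is non-decreasing and $\h^N_0$ has a continuous uniform limit. Our first result drops monotonicity, controls the height itself, and admits measure-valued data.

\begin{theorem}\label{thm:cont}
There is an absolute constant $\delta_*>0$ with the following property. Suppose that
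\[
\sup\{|\h^N_0(X)-\h^N_0(Y)|:|X-Y|\le N^{-\delta_*}\}\to0 .
\]
Set $\mathsf m_N=\lambda_N^{-1}\log\int_\T e^{\lambda_N\h^N_0}$, and suppose $e^{\lambda_N(\h^N_0-\mathsf m_N)}dX\to\mu$ weakly. Then $\h^N-\mathsf m_N\Rightarrow\lambda^{-1}\log\mathbf z^\mu$. If $\h^N_0$ converges uniformly to a continuous function, then the hypotheses hold, and the convergence holds in $\DD([0,T],\mathscr C(\T))$.
\end{theorem}

Every probability measure $\mu$ arises in this way, by rounding smooth profiles that approximate it slowly. The second result makes no assumption on the initial data.

\begin{theorem}\label{thm:all}
Take any initial configurations with $\sigma_N\to\sigma$. There are random constants $\mathsf m_N$ such that every subsequence has a further subsequence along which $\h^N-\mathsf m_N\Rightarrow\lambda^{-1}\log\mathbf z^\mu$, for some possibly random probability measure $\mu$.
\end{theorem}

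The third result identifies $\mu$ for wedges of every polynomial steepness, up to and including macroscopic steps.

\begin{theorem}\label{thm:step}
Let $\mathbb J\subset[0,\infty)$ be a compact interval, with $\sigma$ in its interior, on which $\Phi''$ does not vanish. Let $\kappa\in(0,\frac12]$. Suppose $\h^N_0=u_N+O(1)$ uniformly, where $u_N$ is Lipschitz on $\T$ and $\sigma_N+N^{-1/2}u_N'\in\mathbb J$ almost everywhere. Suppose also that $N^{-\kappa}u_N\to\mathfrak f$ uniformly, and that $0$ is the only maximizer of $\beta\mathfrak f$. Then there are random constants $\mathsf m_N$ with $\h^N-\mathsf m_N\Rightarrow\lambda^{-1}\log\mathbf z^{\delta_0}$.
\end{theorem}

For example, let $\mathfrak a>0$ and $\Phi''<0$ on $[0,2]$. Put two particles on each site of $(-N/2,0]$ and none elsewhere. Then $\mathbf Y^N$ converges to the gradient of the narrow-wedge solution.

\begin{remark}
In \cite{Y18} the centering uses a fixed $\sigma$, and $N^{1/2}(\sigma_N-\sigma)\to m$. If our field converges to $\mathbf u$, then the field with that centering converges to $m+\mathbf u(t,X+2\beta mt)$, which solves the same SBE. So Theorem \ref{thm:cont} contains the SBE limit of \cite{Y18} whenever $\beta\ne0$.
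\end{remark}

\subsection{Additional Background and Comments}
The proof alternates two estimates. Suppose the law of $\eta$ is at most $e^{\HH}\nu$. Logarithms are ignored in this outline.
\begin{itemize}
\item For a time $T$, the height obeys the comparison principle of a Hamilton-Jacobi equation up to an error $T^{6/11}\HH^{5/11}$ (Section \ref{sec:comp}). No coupling is used.
\item If the height oscillates by at most $A$ for a time $T$, then $\HH$ improves to $A(\HH/T)^{1/2}$ (Section \ref{sec:cool}).
\end{itemize}
The iteration closes because $5/11<1/2$. From any configuration, it gives oscillation $1/t$ and $\HH\le t^{-3}$ at time $t=N^{-b}$. For small $b$, the system is then close enough to equilibrium for a Cole-Hopf argument (Section \ref{sec:she}).

Several ingredients are adapted from earlier work. Approximate Cole-Hopf transforms appear in \cite{DT,Y22,Y23}. The dyadic replacement scheme comes from \cite{GJ,GJS}, and versions based on integration by parts appear in \cite{GJSi,JM}. The operator $\sS$ below is the Stein-Chen operator \cite{Ch}. The Feynman-Kac bound is standard \cite{KL}. Lemma \ref{lem:cool} is a crude form of the HWI inequality \cite{OV}, proved with the two-scale splitting of \cite{GOVW}. We use the logarithmic Sobolev inequality of \cite{DP} as a black box. Hydrodynamic limits beyond shocks without attractiveness were obtained in \cite{FT} by a different method, compensated compactness.

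We do not treat the line or the Gaussian case $\beta=0$. We do not identify $\mu$ in the full generality of Theorem \ref{thm:all}. We also do not show that $\mathsf m_N$ can be chosen deterministic in Theorem \ref{thm:step}; this has no effect on $\mathbf Y^N$.

\subsection{Notation}
We take $N$ large and drop the superscript from $\h^N$. Constants $C,c>0$ depend only on the model and on fixed parameters. We write $a\la b$ if $a\le(\log N)^Cb$. A probability is \emph{negligible} if it is $O(N^{-D})$ for every $D$. We put $\eta(B)=\sum_{x\in B}\eta_x$ and $\osc\h=\max\h-\min\h$. The natural filtration is $\mathscr F_t$.

The process $\jj_t$ is a Markov chain with infinite invariant measure $\hat\nu(\jj)=\nu(\eta)$. For finitely supported $f(\jj)$ and an interval $B\subset\Z$ with at most $N$ sites, define
\begin{gather*}
\langle F\rangle_f=\int Ff^2\,d\hat\nu,\qquad\DD_y(f)=\int g(\eta_y)(f(\jj^{y,y+1})-f(\jj))^2d\hat\nu,\\
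\DD_B=\sum_{y,y+1\in B}\DD_y,\qquad\EE=N^2\sum_{y\in\T_N}\DD_y .
\end{gather*}
Here $\jj^{y,y+1}$ is the state after a jump $y\to y+1$. For functions of $\eta$ we use the same notation with $\nu$. A \emph{fiber} of $B$ is a class of states connected by jumps inside $B$. On a fiber, $\hat\nu$ is a multiple of the canonical measure on $B$.

\begin{definition}
An event $E\in\mathscr F_s$ has \emph{cost at most $\HH$} at time $s$ if $\PP(E,\eta_s=\eta)\le e^{\HH}\nu(\eta)$ for all $\eta$.
\end{definition}
The cost does not increase when $s$ increases or $E$ shrinks. Every event has cost at most $\HH_0=CN\log N$, since $\nu(\eta)\ge e^{-\HH_0}$. All cost bounds below lie in $[N^{\kappa_0},N^2]$ for some fixed $\kappa_0>0$.

\section{Microscopic Cole-Hopf Transform}
This section is algebraic. We compute the drift of an exponential of the height, at an arbitrary exponent and reference density. Fix $\rho_{\max}>\sigma$. Estimates are uniform over $\rho\in[0,\rho_{\max}]$ and $0<|\theta|\le N^{-1/3}$. Set
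\[
w(k)=\theta^{-1}(e^{\theta(k-\rho)}-1),\qquad\text{and define $\phi=\phi(\rho,\theta)$ by}\quad\int_0^1\sR(\phi e^{s\theta})ds=\rho .
\]
This choice says that $\E^\phi w=0$. For $F:\Z_{\ge0}\to\R$, let
\[
\sS F(k)=g(k)F(k-1)-\phi F(k),\qquad\sT F(k)=\sum_{i>k}\frac{F(i)\phi^{i-k-1}}{g(k+1)\cdots g(i)} .
\]
Direct computation gives $\sS\sT F=F$ when $\E^\phi F=0$, and
\begin{equation}\label{eq:stein}
\E^{\phi'}\sS F=(\phi'-\phi)\E^{\phi'}F .
\end{equation}
Since $g(k)\asymp k$, the bound $|F(i)|\le C(1+i)e^{|\theta|i}$ implies $|\sT F(k)|\le C'e^{|\theta|k}$. Define
\begin{gather*}
\tau=\sT w,\qquad\bar\tau=\E^\phi\tau,\qquad\upsilon=\sT(\tau/\bar\tau-1),\qquad U=p\tau-\theta^{-1}(p-q)\upsilon,\\
D=\frac{e^\theta-1}{\theta\bar\tau},\qquad\varkappa=N^2(p-q)\phi(e^\theta-1).
\end{gather*}
From $\sS1=g-\phi$ and $\sS\tau=w$ we get
\begin{equation}\label{eq:ids}
g(k)=\phi+w(k)/\bar\tau-\sS^2\upsilon(k),\qquad g(k)w(k-1)=\phi w(k)+\sS^2\tau(k).
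\end{equation}

\begin{lemma}\label{lem:exp}
The functions $\phi$ and $D$ are uniformly Lipschitz in $\rho$. Moreover $\bar\tau\asymp1$, and
\[
D=\Phi'(\rho)+O(\theta^2),\qquad\phi\,\frac{e^\theta-1}\theta=\Phi(\rho)+\frac{\theta^2}{24}\frac{\Phi^2\Phi''}{(\Phi')^2}(\rho)+O(|\theta|^3).
\]
If $\rho=\sigma_N$ and $\theta=\lambda_NN^{-1/2}$, then $\varkappa=\lambda_Nv_N+o(1)$ and $\E^\phi U=O(N^{-1/2})$.
\end{lemma}
\begin{proof}
By \eqref{eq:stein}, $\bar\tau=\partial_{\phi'}\E^{\phi'}w|_{\phi'=\phi}=(\sR(\phi e^\theta)-\sR(\phi))/(\theta\phi)$. So $1/D$ is the average of $\sR'$ between $\phi$ and $\phi e^\theta$. With $\phi_*=\phi e^{\theta/2}$, the definition of $\phi$ gives
\[
\rho=\sR(\phi_*)+\tfrac1{24}\theta^2(\phi_*\sR'+\phi_*^2\sR'')(\phi_*)+O(\theta^4).
\]
The regularity claims and expansions follow, using $\sR''/\sR'=-\Phi''/(\Phi')^2$. They imply the formula for $\varkappa$.

Next, apply $\E^{\phi'}$ to the first identity in \eqref{eq:ids} and differentiate twice at $\phi'=\phi$. This gives $\E^\phi\upsilon=\sR''/(2\sR')+O(\theta)$. Hence $\E^\phi U=-\frac14\mathfrak a\lambda_N^{-1}\sR''/\sR'+\frac12\sR'+O(N^{-1/2})$, with derivatives taken at $\Phi(\sigma_N)$. The main terms cancel by the choice of $\lambda_N$.
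\end{proof}

\begin{lemma}\label{lem:drift}
Let $Z_x=e^{\theta(\jj_x-\Psi_x)}$, where $\rho_x=\Psi_x-\Psi_{x-1}\in[0,\rho_{\max}]$. A subscript $x$ indicates the choice $\rho=\rho_x$. Sums run over one period if $Z$ is periodic, and over $\Z$ if $Z$ is summable. With $\mathfrak b=p\phi(e^\theta-1)+(p-q)D$,
\begin{equation}\label{eq:drift1}
\LL\sum_xZ_x=\sum_xZ_{x-1}\big\{-\varkappa_x+N^2(\mathfrak b_x-\mathfrak b_{x-1})-N^2\theta(e^\theta-1)\sS_x^2U_x(\eta_x)\big\}.
\end{equation}
If $\rho_x\equiv\sigma_N$ and $\varphi$ is periodic, then
\begin{align}
\LL\sum_x\varphi_xZ_x={}&\sum_xZ_x\big\{-\varkappa\varphi_x+N^2D[p(\varphi_{x+1}-\varphi_x)+q(\varphi_{x-1}-\varphi_x)]\big\}\label{eq:drift2}\\
&+N^2(e^\theta-1)\sum_xZ_{x-1}\big\{-\theta\varphi_x\sS^2U(\eta_x)+q(\varphi_x-\varphi_{x-1})\sS^2\upsilon(\eta_x)\big\}.\nonumber
\end{align}
\end{lemma}
\begin{proof}
We have $\LL Z_x=N^2(e^\theta-1)Z_x[qg(\eta_{x+1})-pe^{-\theta}g(\eta_x)]$. Therefore
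\[
\LL\sum_x\varphi_xZ_x=N^2(e^\theta-1)\sum_xZ_{x-1}g(\eta_x)\big[q\varphi_{x-1}-p\varphi_x-p\theta\varphi_xw_x(\eta_x-1)\big].
\]
Insert \eqref{eq:ids}, use $\theta Z_{x-1}w_x(\eta_x)=Z_x-Z_{x-1}$, and sum by parts.
\end{proof}

For a large exponent, $U$ is positive, so the last term in \eqref{eq:drift1} is dissipative on average by \eqref{eq:stein}. We need a truncated form of this. From now on, $\Lambda=\log^4N$ and $M_0=\lceil\log^2N\rceil$.

\begin{lemma}\label{lem:trunc}
Let $|\theta|=\Lambda N^{-1/2}$. There is a function $0\le\hat U\le C$, vanishing on $(M_0,\infty)$, such that $\sS^2U\ge\sS^2\hat U-N^{-10}$.
\end{lemma}
\begin{proof}
We first show that $U\asymp1$ on $[0,M_0]$. There $\tau$ and $\upsilon$ are bounded, and $(p-q)/\theta\to0$, so it suffices to bound $\tau(k)$ from below. If $k\ge\rho$, all terms of $\sT w(k)$ are non-negative, and the first is $w(k+1)/g(k+1)\ge c$. If $k<\rho$, then $\E^\phi w=0$ gives
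\[
\tau(k)=-g(k)!\,\phi^{-k-1}\sum_{i\le k}w(i)\phi^i/g(i)!\ge c|w(0)|/\phi\ge c,
\]
because $\phi\asymp\rho$.

On $[0,M_0]$, put $\hat U(k)=U(k)/(1+2^{k-M_0/2})$ and $W=U-\hat U$. There $0<W(k)\le CW(k-1)$. So
\[
\sS^2W(k)=g(k)[g(k-1)W(k-2)-2\phi W(k-1)]+\phi^2W(k)\ge0
\]
for $C'\le k\le M_0$, while $\sS^2W(k)=O(2^{-M_0/2})$ for $k<C'$. For $k>M_0$ we have $|\sS^2\hat U(k)|\le N^{-10}$, and \eqref{eq:ids} gives
\[
\sS^2U(k)=p[g(k)w(k-1)-\phi w(k)]+\theta^{-1}(p-q)[g(k)-\phi-w(k)/\bar\tau].
\]
This is positive, since $w(k-1)\ge cM_0$ and $w(k)\le2w(k-1)$.
\end{proof}

\section{Comparison Principles}\label{sec:comp}
We now compare $\h$ with approximate solutions of $\partial_t\psi=G(\partial_X\psi)$, where
\[
G(\s)=-\tfrac12\mathfrak aN\big[\Phi(\sigma_N+N^{-1/2}\s)-\Phi(\sigma_N)-N^{-1/2}\s\,\Phi'(\sigma_N)\big].
\]

\subsection{Microscopic Principle}
The error will depend on the cost, which improves with time. The next definition records this.
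\begin{definition}
A \emph{chain} on $[s,t]\subset[0,1]$ consists of deterministic times $s=t_0<\dots<t_J=t$, with $J=O(\log N)$, and events $E_i\in\mathscr F_{t_i}$ of cost at most $\HH_i$ at time $t_i$, for $i<J$. Its \emph{error} is
\[
\mathfrak e=\sum_i(t_{i+1}-t_i)^{6/11}\HH_i^{5/11}.
\]
A statement holds \emph{along the chain} if it holds on $\bigcap E_i$ outside an event of negligible probability. The chain is \emph{typical} if $\PP(\bigcap E_i)\to1$.

A \emph{barrier of sign $\pm$} is a deterministic smooth function $\psi_r(X)$ on $[s,t]\times\R$ with $\sigma_N+N^{-1/2}\partial_X\psi\in[0,\rho_{\max}]$, which is either $1$-periodic or satisfies $\pm(\psi_r(X)-\psi_r(0))\ge|X|-N$. Its \emph{residual} is
\[
\mathfrak r_r=\|\partial_r\psi_r-G(\partial_X\psi_r)\|_\infty+\|\partial_X^2\psi_r\|_\infty .
\]
\end{definition}

\begin{prop}\label{prop:comp}
Let $\psi$ be a barrier of sign $\pm$. Along any chain on $[s,t]$, for all $r\in[s,t]$,
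\[
\sup_X\pm(\h_r-\psi_r)\le\sup_X\pm(\h_s-\psi_s)+\frac C{\log N}+(\log N)^C\Big(\mathfrak e+\int_s^t\mathfrak r_{r'}dr'\Big).
\]
\end{prop}

Constant barriers give approximate maximum and minimum principles. The proof needs two static estimates. The first says that $\sS^2\hat U$ behaves like a Wick square, which is bounded below up to a Dirichlet form.

\begin{lemma}\label{lem:wick}
Let $\hat U$ be as in Lemma \ref{lem:trunc}. For $0<\ell\le N$ and $B=[x,x+\ell-1]\cap\Z$,
\[
-\langle\sS^2\hat U(\eta_x)\rangle_f\la\ell^{-1}\langle1\rangle_f+\ell\DD_B(f).
\]
\end{lemma}
\begin{proof}
Since $|\sS^2\hat U|\la1$, we may assume $\ell\ge8$. Take $x=1$ and $\langle1\rangle_f=1$, and drop the subscript $f$. Put $\DD=\DD_B(f)$ and $\mathfrak B=\ell^{-1}+\ell\DD$. Note that $\DD^{1/2}\le\mathfrak B$.

\emph{Step 1: large occupation numbers.} Let $M_1=C_0M_0$, with $C_0$ a large integer. For $y\in B\setminus\{1\}$, let
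\[
a_i=\langle\mathbf 1\{\eta_1\le M_0+2+i,\ \eta_y\ge M_1-i\}\rangle .
\]
For $i\le M_0$, moving a particle from $y$ to $1$ maps the $i$-th event injectively into the next one. It multiplies $\nu$ by $g(\eta_y)/g(\eta_1+1)\ge4$. Using $f^2\le2(f')^2+2(f-f')^2$, with $f'$ the value after the move, and Lemma \ref{lem:exch}, we get $a_i\le\frac12a_{i+1}+C\ell\DD$. Hence $a_0\le2^{-M_0}+C\ell\DD\le C\mathfrak B$.

\emph{Step 2: exchanges.} Put $X_y=g(\eta_y)\mathbf 1_{\eta_y\le M_1}-\phi$. Suppose $|F|\la1$, that $F$ does not depend on $\eta_y,\eta_z$, and that $F=0$ when $\eta_1>M_0+2$. In the notation of Lemma \ref{lem:exch}, $F(X_y-X_z)$ equals $\sX_{y,z}[F\mathbf 1_{\eta_y<M_1}\mathbf 1_{\eta_z<M_1}]$ unless $\max(\eta_y,\eta_z)\ge M_1$. So that lemma and Step 1 give
\begin{equation}\label{eq:swap}
|\langle F(X_y-X_z)\rangle|\la\langle F^2\rangle^{1/2}(|y-z|\DD)^{1/2}+\mathfrak B .
\end{equation}
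Similarly, let $W\in\{\sS\hat U,\hat U\}$ and $2\le y\le4$, and let $|F|\la1$ be independent of $\eta_1,\eta_y$. Using $\sX_{1,y}[W(\eta_1)\mathbf 1_{\eta_y<M_1}F]$, we obtain
\begin{equation}\label{eq:peel}
|\langle(\sS W(\eta_1)-W(\eta_1)X_y)F\rangle|\la\mathfrak B .
\end{equation}

\emph{Step 3: dyadic scales.} Let $X^{(j)}$ be the average of $X_y$ over $2^j<y\le2^{j+1}$. Let $J$ be the largest integer with $2^{J+2}\le\ell$. For $j\le J$, set
\[
P_j=\langle\hat U(\eta_1)X^{(j)}X^{(j+1)}\rangle,\qquad Q_j=\langle\hat U(\eta_1)(X^{(j)})^2\rangle\ge0 .
\]
Two applications of \eqref{eq:peel} give $|\langle\sS^2\hat U(\eta_1)\rangle-P_0|\la\mathfrak B$.

The difference $Q_j-P_j$ is an average of terms $\langle\hat UX^{(j)}(X_y-X_z)\rangle$. Remove the summand $2^{-j}X_y$ from $X^{(j)}$ and apply \eqref{eq:swap}. Since $\hat U^2\le C\hat U$, this gives $|Q_j-P_j|\la2^{-j}+(2^j\DD Q_j)^{1/2}+\mathfrak B$. Hence
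\begin{equation}\label{eq:QP}
Q_j\le2P_j+(\log N)^C(2^{-j}+\mathfrak B).
\end{equation}
In particular $-P_J\la\mathfrak B$. For $j<J$, \eqref{eq:swap} gives $|P_j-P_{j+1}|\la(2^j\DD Q_{j+1})^{1/2}+\mathfrak B$. By Young's inequality and \eqref{eq:QP},
\[
P_j\ge P_{j+1}-2^{j-J}Q_{j+1}-(\log N)^C\mathfrak B\ge(1-2^{j+1-J})P_{j+1}-(\log N)^{C'}\mathfrak B .
\]
The coefficient lies in $[0,1]$ and $J=O(\log N)$. Downward induction gives $-P_0\la\mathfrak B$.
\end{proof}

Given a barrier of sign $\pm$, take $\theta=\pm\Lambda N^{-1/2}$ and $\Psi_x=\sigma_Nx+N^{1/2}(\psi_r(x/N-c_Nr)-v_Nr)$. Then $Z_x=e^{\pm\Lambda(\h-\psi)}$ at the lattice points. With sums as in Lemma \ref{lem:drift}, put
\[
\mathcal M=N^{-1}\sum_xZ_x,\qquad\pi_x=Z_x/\mathcal M,\qquad\bar\pi_x=\sum_{x'\equiv x\bmod N}\pi_{x'} .
\]
Thus $\bar\pi$ has average one on $\T_N$. The second static estimate says that it rarely has a sharp peak.

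\begin{lemma}\label{lem:peak}
If $M\ge\Lambda^3+\Lambda\|\partial_X^2\psi\|_\infty^{1/2}$, then $\langle\mathbf 1\{\max\bar\pi\ge M\}\rangle_f\la M^{-3}\EE(f)+N^{-10}\langle1\rangle_f$.
\end{lemma}
\begin{proof}
Since $\eta_x-\rho_x\ge-\rho_{\max}$, in one of the two directions $\bar\pi$ decreases by at most a factor $e^{-\rho_{\max}|\theta|}$ per step. So $\max\bar\pi\le CN|\theta|$, and we may assume $M\le CN|\theta|$. Let $j=\lceil3N/M\rceil\ge c/|\theta|$.

Suppose $\bar\pi_x\ge M$. There are $y_-<x<y_+$ within distance $j$ of $x$ such that $\bar\pi_{y_\pm}\le M/3$. Let $\bar\rho_x\in[0,\rho_{\max}]$ be the average of $\rho_{x'}$ over $x'\equiv x$, with weights $\pi_{x'}/\bar\pi_x$. These weights are deterministic, because $\h$ is periodic. By Jensen's inequality, for $|y-x|\le j$,
\[
\log(\bar\pi_y/\bar\pi_x)\ge\theta[\jj_y-\jj_x-\bar\rho_x(y-x)]-C\Lambda\|\partial_X^2\psi\|_\infty M^{-2}.
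\]
The last term is $o(1)$. So the intervals $(y_-,x]$ and $(x,y_+]$ can be labelled $I_+,I_-$ in such a way that
\begin{equation}\label{eq:exdef}
\eta(I_+)\ge\bar\rho_x|I_+|+|\theta|^{-1},\qquad\eta(I_-)\le\bar\rho_x|I_-|-|\theta|^{-1}.
\end{equation}

Cover $\T_N$ by blocks $B$ of length $4j$, with bounded overlap, so that each $[x-j,x+j]$ lies in a block. Let $E_B$ be the event that \eqref{eq:exdef} occurs inside $B$ for some $x,y_\pm$. We bound its canonical probability when $B$ has density $m$. Let $\rho'$ be as in Lemma \ref{lem:can}(ii).

Suppose $m\le\rho'$. Use the first inequality in \eqref{eq:exdef} if $m\le\bar\rho_x$, and the second otherwise. The measures $\mathbf P_m$ increase stochastically with $m$, so the chosen event is at most as likely under $\mathbf P_m$ as under $\mathbf P_{\bar\rho_x}$. Chernoff's bound with parameter $c/(j|\theta|)\le1$ gives probability at most $e^{-c/(j\theta^2)}\le e^{-cM/\Lambda^2}$. Lemma \ref{lem:can}(i) transfers this to the canonical measure, with a polynomial loss.

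If $m>\rho'$, Lemma \ref{lem:can}(ii) bounds the canonical probability of the second event by $Ce^{-1/|\theta|}\le Ce^{-cM/\Lambda^2}$.

As $M\ge\Lambda^3$, a union bound shows that $E_B$ has canonical probability at most $e^{-cM/\Lambda^2}$ for all $m$. Apply Lemma \ref{lem:block} and sum over $B$. The coefficient of $\EE$ is $C\Lambda^2M^{-1}j^2N^{-2}\la M^{-3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comp}]
It suffices to treat one interval of the chain, with $C/\log^2N$ in place of $C/\log N$. Denote it by $[s,s+T]$, and its cost bound by $\HH$.

\emph{Step 1: a supermartingale.} Lemma \ref{lem:exp} gives $\varkappa_x=\theta N^2(p-q)\Phi(\rho_x)+O(\Lambda^3)$ and $N^2|\mathfrak b_x-\mathfrak b_{x-1}|\le C\Lambda\|\partial_X^2\psi\|_\infty$. By the definitions of $c_N$, $v_N$ and $G$, we get $|\theta\partial_r\Psi_{x-1}+\varkappa_x|\la1+\mathfrak r$. So \eqref{eq:drift1} and Lemma \ref{lem:trunc} yield
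\[
\frac{(\partial_r+\LL)\mathcal M}{\mathcal M}\le(\log N)^C(1+\mathfrak r)+\mathcal V,\qquad\mathcal V=-N\theta(e^\theta-1)\sum_x\pi_{x-1}\sS_x^2\hat U_x(\eta_x).
\]
Here $0<N\theta(e^\theta-1)\la1$. A jump across the bond $(y,y+1)$ multiplies $\mathcal M$ by $1+d$, where $|d|\asymp|\theta|\bar\pi_y/N=o(1)$. Since $\sqrt{1+d}\le1+d/2-d^2/16$,
\begin{equation}\label{eq:sqrt}
\frac{(\partial_r+\LL)\mathcal M^{1/2}}{\mathcal M^{1/2}}\le(\log N)^C(1+\mathfrak r)+\tfrac12\mathcal V-c\mathcal Q,\qquad\mathcal Q=\theta^2\sum_{y\in\T_N}g(\eta_{y+1})\bar\pi_y^2 .
\end{equation}

\emph{Step 2: a quadratic form bound.} Choose
\[
\e=\big(\max(T,N^{-2})/\HH\big)^{6/11},\quad M=\e^{-2/3}+\Lambda\|\partial_X^2\psi_r\|_\infty^{1/2},\quad K_1=(M/\e)^{1/2},\quad K_2=1/\e .
\]
Then $N^{-3}\le\e\le N^{-c}$. Take Lipschitz functions with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ on $[0,1]$ and $\chi_1=0$ on $[2,\infty)$. Put $\omega_{x,i}=\pi_{x-1}^{1/2}\chi_i(\bar\pi_{x-1}/M)$. Apply Lemma \ref{lem:wick} at the site $x$ to $f\omega_{x,i}$, with $\ell_i=N/K_i$.

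A jump inside the block that starts at $x$ does not change $Z_{x'}$ for any $x'\equiv x-1$. It affects $\omega_{x,i}$ only through $\mathcal M$, and hence by at most $C\pi_{x-1}^{1/2}|\theta|\bar\pi_y/N$. So, for each bond $(y,y+1)$ of that block,
\[
\DD_y(f\omega_{x,i})\le2\int\omega_{x,i}^2g(\eta_y)(f(\jj^{y,y+1})-f)^2d\hat\nu+C\theta^2N^{-2}\langle\pi_{x-1}g(\eta_{y+1})\bar\pi_y^2\rangle_f .
\]
We have $\sum_x\pi_x=N$. Also, the sum of $\omega_{x,1}^2$ over those $x$ whose block contains a given bond modulo $N$ is at most $2M\ell_1$. Summing over $x$ and $i$ gives
\[
\langle\mathcal V\rangle_f\la K_1\langle1\rangle_f+K_2\langle\mathbf 1\{\max\bar\pi\ge M\}\rangle_f+\Big(\frac M{K_1^2}+\frac1{K_2}\Big)\EE(f)+\Big(\frac1{K_1}+\frac1{K_2}\Big)\langle\mathcal Q\rangle_f .
\]
The last term is absorbed by $c\mathcal Q$, since $K_1,K_2\ge N^c$. By Lemma \ref{lem:peak}, the second term is $\la\e\EE(f)+\langle1\rangle_f$. Young's inequality gives $K_1\la\e^{-5/6}+\mathfrak r$. Therefore
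\[
\langle\tfrac12\mathcal V-c\mathcal Q\rangle_f\la(\e^{-5/6}+\mathfrak r)\langle1\rangle_f+\e\EE(f).
\]

\emph{Step 3: conclusion.} Apply Lemma \ref{lem:fk}. Outside negligible probability, the integral of the left side of \eqref{eq:sqrt} over any $[s,r]$, with $r\le s+T$, is
\[
\la T\e^{-5/6}+\e\HH+\textstyle\int\mathfrak r\la T^{6/11}\HH^{5/11}+N^{-2/11}+\int\mathfrak r .
\]
The process $(\mathcal M_r/\mathcal M_s)^{1/2}$, divided by the exponential of this integral, is a positive local martingale started at $1$. It stays below $e^{\log^2N}$ outside probability $e^{-\log^2N}$. Finally, $\log\mathcal M_r=\Lambda\sup_X\pm(\h_r-\psi_r)+O(\log N)$, by the slope and growth conditions on $\psi$ and the bound $\osc\h\le\sigma_NN^{1/2}$. Divide by $\Lambda=\log^4N$.
\end{proof}

\subsection{Hopf-Lax Bounds}\label{sub:hl}
In this subsection, in Section \ref{sec:cool}, and in the proof of Theorem \ref{thm:step}, we assume $\beta>0$. For $\beta<0$, apply the same arguments to $-\h$, with $-G(-\s)$ in place of $G(\s)$. Proposition \ref{prop:comp} is symmetric in the sign. The one-sided bound $\partial_X\h\ge-\sigma_NN^{1/2}$ is used only to find an interval next to a maximum on which the height stays high, and the side is irrelevant.

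Let $\mathbb J$ be an interval as in Theorem \ref{thm:step}; a small neighborhood of $\sigma$ always qualifies. Take $\rho_{\max}\ge\max\mathbb J$. Put $\mathscr P=N^{1/2}(\mathbb J-\sigma_N)$. Then $G''\asymp1$ on $\mathscr P$, and $\mathscr P\supset[-\epsilon_1N^{1/2},\epsilon_1N^{1/2}]$ for some fixed $\epsilon_1\in(0,\sigma/2)$. Define $L_T(z)=\max_{\s\in\mathscr P}(\s z-TG(\s))$. Since $G(\s)\asymp\s^2$,
\begin{equation}\label{eq:L}
L_T(0)=0,\qquad L_0(z)\ge\epsilon_1N^{1/2}|z|,\qquad c\min(z^2/T,N^{1/2}|z|)\le L_T(z)\le Cz^2/T .
\end{equation}

\begin{corollary}\label{cor:hl}
Along any chain on $[s,t]$, the following hold for some $\mathfrak e'\la1+\mathfrak e$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all $Y$, we have $\h_t(Y)\le\sup_{X\in\R}[\h_s(X)-L_{t-s}(X-Y)]+\mathfrak e'$.
\item For all $X_0,m\in\R$: if $\h_s\ge m-L_0(X_0-\cdot)$, then $\h_t\ge m-L_{t-s}(X_0-\cdot)-\mathfrak e'$.
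\end{enumerate}
\end{corollary}
\begin{proof}
Let $\Gamma_T(z)=\log\sum_\s e^{\s z-TG(\s)}$, where $\s$ runs over a grid in $\mathscr P$ of mesh in $[\frac12,1]$ that contains both endpoints. For $T\le1$, we have $L_T-C\le\Gamma_T\le L_T+C\log N$. Regard the normalized summands as a probability law for $\s$. The exponent is at most $L_T(z)-cT(\s-\s_*)^2$, where $\s_*$ is the maximizer. So the variance of this law is $\la\min(N,1/T)$.

Now $\partial_z\Gamma$ is the mean of $\s$, $\partial_z^2\Gamma$ is its variance, and $-\partial_T\Gamma$ is the mean of $G(\s)$. Hence $\Gamma_{t-r}(X-Y)$ is a barrier of sign $+$, and $-\Gamma_{r-s}(X_0-X)$ is a barrier of sign $-$. Both have $\int\mathfrak r\la1$. Apply Proposition \ref{prop:comp} for $O(N)$ lattice points $Y$ and $X_0$ in $[0,1]$. The remaining points follow by periodicity and because $L_T$ is $CN^{1/2}$-Lipschitz.
\end{proof}

\section{Almost-Stationary Approximations}\label{sec:cool}
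We show that the dynamics quickly brings any configuration close to equilibrium. The first step converts a bound on the oscillation into a bound on the cost.

\begin{lemma}\label{lem:cool}
Let $E\in\mathscr F_s$ have cost at most $\HH$, and let $1\le A^2\le\HH/T$. Suppose that $\PP(E,\osc\h_t>A)\le\log^{-2}N$ for each $t\in[s,s+T]$. Then there is $E'\subset E$ in $\mathscr F_{s+T}$, with $\PP(E\setminus E')\le2\log^{-2}N$, whose cost at time $s+T$ is at most $A(\HH/T)^{1/2}\log^3N$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:fk}, there is a deterministic $t\in[s,s+T]$ at which the density $f$ of $\PP(E,\eta_t\in\cdot)$ satisfies $\EE(\sqrt f)\le I:=C\HH/T$. Let $K=\lceil(I/A^2)^{1/4}\rceil$. Then $K^2A^2$ and $I/K^2$ are both at most $4A\sqrt I$. Fix a small constant $c_1>0$. If $K^2A^2\ge c_1N$, the trivial bound $\HH_0$ suffices.

Otherwise, split $\T_N$ into $K$ intervals $B_i$ of length $\asymp N/K$. Let $\bar f$ be the conditional expectation of $f$ under $\nu$, given the numbers $n_i=\eta(B_i)$. Tensorizing \eqref{eq:lsi} gives $\int f\log(f/\bar f)d\nu\le CI/K^2$. The negative part of this integral is at most $1$. By Markov's inequality,
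\[
\log(f/\bar f)(\eta_t)\le CA\sqrt I\log^2N
\]
on $E$, outside probability $\log^{-2}N$.

If $\osc\h_t\le A$, then $|n_i-\sigma_N|B_i||\le AN^{1/2}$. So all block densities are within $\sigma/2$ of $\sigma_N$, and Lemma \ref{lem:can}(i) gives
\[
1/\bar f(\eta_t)\ge\nu(\eta(B_i)=n_i\text{ for all }i)\ge\prod_i\mathbf P_{\sigma_N}(\eta(B_i)=n_i)\ge\exp(-CK\log N-CK^2A^2).
\]
Let $E'$ be the part of $E$ on which both bounds hold. There $\log f(\eta_t)\le CA\sqrt I\log^2N$. This bounds the cost of $E'$ at time $t$, and hence at time $s+T$.
\end{proof}

\begin{prop}\label{prop:down}
Let $\kappa\in(0,\frac12]$ and $A_0=CN^\kappa$, and suppose $\osc\h_0\le A_0/2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\HH_*\ge A_0^3\log^8N$. There are a time $t_*\la A_0^2/\HH_*$ and a typical chain on $[0,t_*]$ with error $\la A_0^{12/11}\HH_*^{-1/11}$. There is an event in $\mathscr F_{t_*}$ of probability $1-o(1)$ and cost at most $\HH_*$, on which $\osc\h_{t_*}\le A_0$.
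\item Let $0<b<\kappa$ and $t=N^{-b}$. There is a typical chain on $[0,t]$ with error $\la N^{\frac9{11}\min(\kappa,1/3)}$. There is an event in $\mathscr F_t$ of probability $1-o(1)$ and cost $\la N^{3b}$, on which $\osc\h_t\le CN^b$.
\end{enumerate}
\end{prop}
\begin{proof}
Both constructions have $O(\log N)$ steps, and each step discards probability $O(\log^{-2}N)$.

(i) If $\HH_*\ge\HH_0$, take $t_*=0$ and the empty chain. Otherwise put $\HH_i=2^{-i}\HH_0$ and $T_i=A_0^2\log^8N/\HH_i$, for as long as $\HH_i>\HH_*$. Suppose we have reached cost $\HH_i$, and append an interval of length $T_i$. The error so far is $\la A_0^{12/11}\HH_*^{-1/11}\le A_0^{9/11}$. So Proposition \ref{prop:comp}, with constant barriers, keeps the oscillation below $A_0$. Lemma \ref{lem:cool} then reduces the cost to $\HH_i/\log N\le\HH_{i+1}$.

(ii) First apply (i) with $\HH_*=A_0^3\log^8N$. This takes time $\la1/A_0$, which is $o(N^{-b})$. The chain is empty unless $A_0^3\le\HH_0$, so its error has the required size.

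Now suppose that, at time $s$, we have an event on which $\osc\h_s\le A$, with cost at most $\HH(A)=\min(\HH_0,A^3\log^8N)$. Here $cN^b\le A\le A_0$. Append an interval of length $T=C_1/A$, where $C_1$ is a large constant. Its error is
\[
\la A^{-6/11}\min(N,A^3)^{5/11}\le\min(A,N^{1/3})^{9/11}.
\]
So during this interval the maximum of $\h$ rises, and the minimum falls, by at most $o(A)$.

Suppose $\osc\h_s\ge A/2$. Since $\partial_X\h\ge-\sigma_NN^{1/2}$, there is an interval of length $A/(4\sigma_NN^{1/2})$ next to a maximizer on which $\h_s\ge\min\h_s+A/4$. Let $X_0$ be its midpoint, and put $c_0=\epsilon_1/(16\sigma)$. By \eqref{eq:L}, $\h_s\ge\min\h_s+c_0A-L_0(X_0-\cdot)$ on all of $\R$. Corollary \ref{cor:hl}(ii) and \eqref{eq:L} give
\[
\min\h_{s+T}\ge\min\h_s+c_0A-C/T-o(A).
\]
For large $C_1$, it follows that $\osc\h_{s+T}\le A':=(1-c_0/4)A$. This also holds if $\osc\h_s<A/2$. Lemma \ref{lem:cool}, with oscillation bound $2A$, reduces the cost to $CA^3\log^7N$. So the cost is now at most $\HH(A')$.

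Iterate until the next step would pass the time $N^{-b}$. The step lengths grow geometrically, so at that point $A\asymp N^b$. Finish with one shorter interval, during which the oscillation stays below $2A$.
\end{proof}

\section{Compactness and Convergence to the SHE}\label{sec:she}
Once the cost is a small power of $N$, we use the exponent $\lambda_N$ in place of $\Lambda$.

\begin{prop}\label{prop:she}
There is an absolute constant $\delta>0$ with the following property. Let $t_N\to0$, and suppose there are events in $\mathscr F_{t_N}$ of probability $1-o(1)$ and cost at most $N^\delta$. Put
\[
\mathsf m_N=\lambda_N^{-1}\log\textstyle\int_\T e^{\lambda_N\h_{t_N}},\qquad\mu_N=e^{\lambda_N(\h_{t_N}-\mathsf m_N)}dX .
\]
If $\mu_N\to\mu$ in law along a subsequence, then $\h-\mathsf m_N\Rightarrow\lambda^{-1}\log\mathbf z^\mu$ along it. If $\h_{t_N}$ converges uniformly in probability to a deterministic continuous function, then $\h_{t_N+\cdot}-\mathsf m_N$ converges in $\DD([0,T],\mathscr C(\T))$.
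\end{prop}

Condition on the given event and restart the clock at $t_N$. The cost is at most $2N^\delta$. Fix $T$, and take $\rho=\sigma_N$ and $\theta=\lambda_NN^{-1/2}$. Set $Z_{t,x}=\exp\{\theta(\jj_{t,x}-\sigma_Nx)+\varkappa t\}$. We shift $\jj$ by an integer, depending on the state at the new time zero, so that $N^{-1}\sum_xZ_{0,x}=1+O(\theta)$. Let $Z_t(X)$ be this function in the moving frame, with $\log Z$ interpolated linearly. Let $(Z_t,\varphi)$ be the lattice Riemann sum for $\int Z_t\varphi$. In multiples $C\delta$ below, the constant $C$ is absolute.

Call $\eta$ \emph{good} if every interval $B$ with at most $N$ sites satisfies
\[
|\eta(B)-\sigma_N|B||+\Big|\sum_{x\in B}(g(\eta_x)-\Phi(\sigma_N))\Big|\le N^{2\delta}|B|^{1/2}.
\]
Chernoff's bound and Lemma \ref{lem:can}(i) give $\nu(\text{not good})\le\exp(-cN^{2\delta})$. The total jump rate is $O(N^3)$, so a similar bound holds for the stationary process on all of $[0,T]$. By the cost bound, our process is good throughout $[0,T]$ outside negligible probability.

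Let $\mathfrak t$ be the first time at which $\eta$ is not good or $(Z_t,1)>N^\delta$. Before $\mathfrak t$,
\begin{equation}\label{eq:apriori}
|\log Z_t(X)-\log Z_t(Y)|\le CN^{2\delta}|X-Y|^{1/2},\qquad\|Z_t\|_\infty\le CN^{5\delta}.
\end{equation}
By Lemma \ref{lem:exp} and \eqref{eq:apriori}, $Z=e^{\lambda_N(\h-\mathsf m_N)+o(1)}$ uniformly, provided the initial state is good. So it suffices to study $Z$. We first prove a Boltzmann-Gibbs estimate.

\begin{lemma}\label{lem:bg}
Let $k\in\{2,3\}$, and suppose $|W(i)|\le C$ for $i\le N^{1/2}$. Let $a_x(s)$ be deterministic, with $|a_x|\le1$. Outside negligible probability,
\[
\sup_{t\le T\wedge\mathfrak t}\Big|\int_0^tN^{(k-3)/2}\sum_{x\in\T_N}a_x(s)Z_{s,x-1}\sS^kW(\eta_{s,x})ds\Big|\le N^{-1/2+C\delta}.
\]
\end{lemma}
\begin{proof}
Fix $x$. Let $X^{(j)}$ be the average of $g(\eta_y)-\phi$ over $2^j<y-x+1\le2^{j+1}$. Put $P_j=W(\eta_x)X^{(j)}\cdots X^{(j+k-1)}$, and let $J$ be the largest integer with $2^{J+k}\le N$. Since $\phi=\Phi(\sigma_N)+O(N^{-1/2})$, good configurations satisfy $|X^{(j)}|\le CN^{2\delta}2^{-j/2}$. So $P_J$ contributes at most $N^{-1/2+C\delta}$.

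By \eqref{eq:two}, $\sS^kW(\eta_x)-P_0$ is a sum of $k$ averages of terms $\sX_{y,z}[F]$, to which we assign the level $j=0$. For $j<J$, the difference $P_j-P_{j+1}$ is an average of such terms with $F=W(\eta_x)X^{(j+1)}\cdots X^{(j+k-1)}$. At level $j$, the sites $y,z$ lie in $B=[x,x+2^{j+k+1})$. On good configurations, $\mathsf G_{y,z}[F]\le N^{C\delta}2^{-j(k-1)}$.

The weight $Z_{x-1}$ is constant on the fibers of $B$. So Lemma \ref{lem:exch} and Young's inequality give
\[
\pm\langle N^{(k-3)/2}a_xZ_{x-1}\sX_{y,z}[F]\rangle_f\le\e N^22^{-j}\DD_B(f)+C\e^{-1}N^{k-5}4^j\langle Z_{x-1}^2\mathsf G_{y,z}[F]\rangle_f .
\]
Average over $y,z$ and sum over $x$. The first terms add up to at most $C\e\EE(f)$. Before $\mathfrak t$, the functions in the second terms add up to at most $\e^{-1}N^{k-4+C\delta}2^{j(3-k)}\le\e^{-1}N^{-1+C\delta}$. Take $\e=N^{-1/2}$, apply Lemma \ref{lem:fk} to the difference of the two functions, and sum over the $O(\log N)$ levels.
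\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:she}]
\emph{Step 1: the approximate equation.} Let $\varphi_s$ be a deterministic test function with $\|\varphi_s\|_{\mathscr C^3}\le CN^{20\delta}$. Write $\sS^2U=(\E^\phi U)\sS^21+\sS^3\sT(U-\E^\phi U)$, and recall that $\E^\phi U=O(N^{-1/2})$. After division by $N$, the second line of \eqref{eq:drift2} is a sum of three terms of the kind in Lemma \ref{lem:bg}, each multiplied by $O(N^{20\delta})$. In the first line, use Taylor's formula and $D=\Phi'(\sigma_N)+O(1/N)$. The transport term cancels the motion of the frame. For small $\delta$, outside negligible probability and for all $t\le T\wedge\mathfrak t$,
\begin{equation}\label{eq:mp}
(Z_t,\varphi_t)=(Z_0,\varphi_0)+\int_0^t\big(Z_s,\partial_s\varphi_s+\tfrac12\Phi'(\sigma_N)\Delta\varphi_s\big)ds+\mathsf M^\varphi_t+O(N^{-1/3}).
\end{equation}
The martingale $\mathsf M^\varphi$, which we stop at $\mathfrak t$, has jumps of size $O(1/N)$. Before $\mathfrak t$, its predictable bracket grows at the rate
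\begin{equation}\label{eq:br}
\sum_x\varphi_x^2Z_x^2\big[pg(\eta_x)(e^{-\theta}-1)^2+qg(\eta_{x+1})(e^\theta-1)^2\big]=(\lambda^2\zeta^2+o(1))\int_\T Z^2\varphi^2+O(N^{-1/5}).
\end{equation}
For the equality, average $g$ over blocks of length about $N^{1/2}$, using goodness and \eqref{eq:apriori}.

\emph{Step 2: moments.} Let $\mathsf p_t$ be the heat kernel of $\frac12\Phi'(\sigma_N)\Delta$ on $\T$. Put $\epsilon_N=N^{-10\delta}$ and $\bar Z_t(X)=(Z_t,\mathsf p_{\epsilon_N}(X-\cdot))$. By \eqref{eq:apriori}, $\bar Z/Z\to1$ uniformly before $\mathfrak t$. Taking $\varphi_s=\mathsf p_{t+\epsilon_N-s}(X-\cdot)$ in \eqref{eq:mp} gives, for $t<\mathfrak t$,
\begin{equation}\label{eq:mild}
\bar Z_t(X)=(Z_0,\mathsf p_{t+\epsilon_N}(X-\cdot))+\mathcal I_t(X)+O(N^{-1/3}),\qquad\mathcal I_t(X):=\mathsf M_t^\varphi .
\end{equation}
Fix $r\ge2$, and let $m(t,X)=\|Z_t(X)\mathbf 1_{t<\mathfrak t}\|_{L^r(\PP)}^2$. By \eqref{eq:apriori}, the exceptional events contribute $o(1)$ to this moment. The Burkholder inequality and \eqref{eq:br} give
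\[
m(t,X)\le C+C\|(Z_0,\mathsf p_{t+\epsilon_N}(X-\cdot))\|_{L^r(\PP)}^2+C\int_0^t\!\int_\T\mathsf p_{t+\epsilon_N-s}^2(X-Y)m(s,Y)\,dY\,ds .
\]
The middle term is at most $C/t$, and by H\"older's inequality its integral over $X$ is at most $Ct^{-1+1/r}$. Integrate over $X$ and use the singular Gronwall inequality. Then return to the pointwise bound, split the time integral at $t/2$, and use Gronwall again. We obtain
\begin{equation}\label{eq:mom}
\int_\T m(t,X)dX\le Ct^{-1+1/r},\qquad m(t,X)\le C/t .
\end{equation}
Now \eqref{eq:mp} with $\varphi=1$ and Doob's inequality show that $\sup_{t\le T\wedge\mathfrak t}(Z_t,1)$ is tight. Hence $\PP(\mathfrak t>T)\to1$.

\emph{Step 3: tightness.} Fix $\epsilon>0$. By \eqref{eq:br}, \eqref{eq:mom} and standard heat kernel estimates, for $t,t'\in[\epsilon,T]$,
\[
\|\mathcal I_t(X)-\mathcal I_{t'}(X')\|_{L^r(\PP)}\le C(|t-t'|^{1/4}+|X-X'|^{1/2}+N^{-1/10}).
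\]
On a space-time grid of mesh about $N^{-1/2}$, this is a H\"older bound of exponent $1/5$. Kolmogorov's criterion, with $r$ large, and \eqref{eq:mild} show that the interpolation of $\bar Z$ from this grid is tight in $\mathscr C([\epsilon,T]\times\T)$.

It remains to look inside the cells. Before $\mathfrak t$, the function $\bar Z_t$ is $N^{C\delta}$-Lipschitz. By \eqref{eq:mp} with $\varphi=\mathsf p_{\epsilon_N}(X-\cdot)$ and the Burkholder inequality, its time oscillation in a cell is at most $N^{-1/4+C\delta}$, outside negligible probability. So $\bar Z$ and $Z$ are tight, with continuous limits. If $Z_0$ converges uniformly to a deterministic continuous function, then $m$ is bounded, and the same argument works with $\epsilon=0$.

\emph{Step 4: the limit.} Let $(\mu,\mathbf z)$ be a limit point. The bounds \eqref{eq:mom} give uniform integrability and control the contribution of times near zero. By \eqref{eq:mp} and \eqref{eq:br}, for each smooth $\varphi$,
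\[
\int\mathbf z_t\varphi-\int\varphi\,d\mu-\tfrac12\alpha\int_0^t\!\int\mathbf z_s\Delta\varphi\,ds
\]
is a continuous martingale with bracket $\lambda^2\zeta^2\int_0^t\int\mathbf z_s^2\varphi^2ds$, in a filtration for which $\mu$ is known at time zero. By martingale representation \cite{KS}, $\mathbf z$ is a mild solution of \eqref{eq:she} on an extension of the probability space. By \eqref{eq:mom} with $r=2$, it lies in the uniqueness class. So $\mathbf z=\mathbf z^\mu$. Strict positivity lets us take logarithms, and continuity lets us undo the time shift $t_N$.
\end{proof}

\section{Proofs of Theorems \ref{thm:cont}, \ref{thm:all} and \ref{thm:step}}
In each case we bring the cost below $N^\delta$ and apply Proposition \ref{prop:she}. The proofs differ in how much we retain about the initial data.

\begin{proof}[Proof of Theorem \ref{thm:cont}]
Let $\delta_*=\delta/20$ and $A_0=N^{\delta_*}$. Mollifying $\h_0$ on the scale $1/A_0$ gives a periodic $\psi$ with
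\[
\|\h_0-\psi\|_\infty\to0,\qquad\|\psi'\|_\infty\le A_0,\qquad\|\psi''\|_\infty\le A_0^2 .
\]
Also $\osc\h_0\le A_0/2$. Apply Proposition \ref{prop:down}(i) with $\HH_*=A_0^{20}=N^\delta$. Then $t_*\la A_0^{-18}$, and the error of the chain is $\la A_0^{-8/11}$. The time-independent function $\psi$ is a barrier of both signs, with $\mathfrak r\le CA_0^2$. So Proposition \ref{prop:comp} gives $\sup_{t\le t_*}\|\h_t-\h_0\|_\infty\to0$ in probability. Apply Proposition \ref{prop:she} with $t_N=t_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Every configuration has $\osc\h_0\le\sigma_NN^{1/2}$. Proposition \ref{prop:down}(ii), with $\kappa=\frac12$ and $b=\delta/4$, verifies the hypothesis of Proposition \ref{prop:she} at $t_N=N^{-b}$. The random measures $\mu_N$ are tight because $\T$ is compact.
\end{proof}

For Theorem \ref{thm:step} we must follow the location of the maximum. The next lemma excludes narrow spikes, to which Corollary \ref{cor:hl}(ii) would not apply.

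\begin{lemma}\label{lem:spike}
In the setting of Proposition \ref{prop:down}(ii), suppose $b<0.29$. There is a deterministic $s\in[N^{-b},2N^{-b}]$ such that, with probability $1-o(1)$,
\[
|\h_s(X)-\h_s(Y)|\le\epsilon_1N^{1/2}|X-Y|+CN^{0.9b}\qquad\text{for all }X,Y .
\]
\end{lemma}
\begin{proof}
Take the event from Proposition \ref{prop:down}(ii), and let $f_s$ be the density of $\eta_s$ on it. By Lemma \ref{lem:fk}, we can choose $s$ with $\EE(\sqrt{f_s})\la N^{4b}$. By the maximum and minimum principles, $\osc\h_s\le CN^b$ with probability $1-o(1)$. In that case, every interval of length at least $j=\lceil C'N^{1/2+b}\rceil$ has density within $\epsilon_1/2$ of $\sigma_N$.

Cover $\T_N$ by blocks of length $4j$, as in Lemma \ref{lem:peak}, and put $a=N^{1/2+0.9b}$. Let $E_B$ be the event that $B$ has density within $\epsilon_1/2$ of $\sigma_N$, but some interval $I\subset B$ has $|\eta(I)-\sigma_N|I||>\epsilon_1|I|+a$. By Chernoff's bound and Lemma \ref{lem:can}(i), its canonical probability is at most $e^{-ca}$. By Lemma \ref{lem:block}, the probability that some $E_B$ occurs is
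\[
\la j^2a^{-1}N^{4b-2}+o(1)\la N^{5.1b-3/2}+o(1),
\]
where the $o(1)$ terms carry no logarithmic factor. This tends to zero, which proves the bound at lattice points. Interpolation gives the rest.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
Since $\frac3{11}<0.29$, we can choose $b_1$ with
\[
\tfrac9{11}\min(\kappa,\tfrac13)<b_1<\min(\kappa,0.29).
\]
Put $b_{i+1}=0.95b_i$, stopping once $b_i\le\delta/4$. Let $s_i\in[N^{-b_i},2N^{-b_i}]$ be given by Lemma \ref{lem:spike}, and put $m_i=\max\h_{s_i}$. We prove by induction that, for every $r>0$, there is $c>0$ such that with probability $1-o(1)$,
\begin{equation}\label{eq:loc}
\h_{s_i}(Y)\le m_i-cN^{b_i}\qquad\text{whenever }\operatorname{dist}(Y,\Z)\ge r .
\end{equation}

For $i=1$, Proposition \ref{prop:down}(ii), extended by one interval, gives a typical chain on $[0,s_1]$. Its error is smaller than $N^{b_1}$ by a power of $N$. Let $m_0=\max u_N$, attained at $X_0$. Since $u_N'\in\mathscr P$, we have $\h_0\ge m_0-C-L_0(X_0-\cdot)$. So Corollary \ref{cor:hl}(ii) gives $m_1\ge m_0-o(N^{b_1})$.

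Now let $\operatorname{dist}(Y,\Z)\ge r$, and use Corollary \ref{cor:hl}(i). If $\operatorname{dist}(X,\Z)\ge r/2$, then $\h_0(X)\le m_0-cN^\kappa$. Otherwise $|X-Y|\ge r/2$, and $L_{s_1}(X-Y)\ge cN^{b_1}$ by \eqref{eq:L}. This proves \eqref{eq:loc} for $i=1$.

For the inductive step, use the one-interval chain on $[s_i,s_{i+1}]$, with cost $\la N^{3b_i}$. Its error is $\la N^{(15b_i-6b_{i+1})/11}\le N^{0.85b_i}$. By Lemma \ref{lem:spike}, $\h_{s_i}\ge m_i-CN^{0.9b_i}-L_0(X_*-\cdot)$, where $X_*$ is a maximizer of $\h_{s_i}$. Corollary \ref{cor:hl}(ii) gives $m_{i+1}\ge m_i-o(N^{b_{i+1}})$. The upper bound follows as for $i=1$, with \eqref{eq:loc} at distance $r/2$ in place of the hypothesis on $\h_0$.

At the last index, the cost is at most $N^\delta$. The one-sided slope bound gives $\int_\T e^{\lambda_N(\h_{s_i}-m_i)}\ge cN^{-1/2}$. Together with \eqref{eq:loc}, this shows that $\mu_N\to\delta_0$ in probability, for $t_N=s_i$. Proposition \ref{prop:she} completes the proof.
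\end{proof}

\appendix
\section{Technical Lemmas}
We collect the standard facts used above. Let $B$ be an interval with at most $N$ sites, and let $y,z\in B$. For a function $F$ of configurations with one particle fewer in $B$, define
\begin{align*}
\sX_{y,z}[F]&=g(\eta_y)F(\eta-\delta_y)-g(\eta_z)F(\eta-\delta_z),\\
\mathsf G_{y,z}[F]&=g(\eta_y)F^2(\eta-\delta_y)+g(\eta_z)F^2(\eta-\delta_z).
\end{align*}
If $F$ does not depend on $\eta_y$ or $\eta_z$, then
\begin{equation}\label{eq:two}
F\cdot(g(\eta_y)-g(\eta_z))=\sX_{y,z}[F],\qquad F\cdot\big(\sS W(\eta_y)-W(\eta_y)(g(\eta_z)-\phi)\big)=\sX_{y,z}[W(\eta_y)F].
\end{equation}

\begin{lemma}\label{lem:exch}
The following hold on each fiber of $B$, and hence globally:
\[
\int g(\eta_y)(f(\eta^{y,z})-f(\eta))^2d\hat\nu\le|y-z|\DD_B(f),\qquad\langle\sX_{y,z}[F]\rangle_f^2\le2|y-z|\DD_B(f)\langle\mathsf G_{y,z}[F]\rangle_f .
\]
\end{lemma}
\begin{proof}
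For a configuration $\eta'$ with one particle fewer, the weight $\nu'(\eta')=g(\eta'_y+1)\hat\nu(\eta'+\delta_y)$ does not depend on $y\in B$. Put $f_y=f(\eta'+\delta_y)$. The first integral is $\sum\nu'(f_y-f_z)^2$; telescope along $B$ and use Cauchy-Schwarz. Also $\langle\sX_{y,z}[F]\rangle_f=\sum\nu'F(f_y-f_z)(f_y+f_z)$; use Cauchy-Schwarz again.
\end{proof}

\begin{lemma}\label{lem:fk}
Let $E\in\mathscr F_s$ have cost at most $\HH$, and let $T$ be bounded.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The density $f_t$ of $\PP(E,\eta_t\in\cdot)$ with respect to $\nu$ satisfies $\int_s^\infty\EE(\sqrt{f_t})dt\le C\HH$.
\item Suppose $\langle V_t\rangle_f\le\e\EE(f)$ for all $t$ and $f$. For each $t\le s+T$, we have $\int_s^tV_r(\jj_r)dr\le8\e\HH$ on $E$, outside negligible probability. If $\e\ge N^{-C}$, the bound $9\e\HH$ holds simultaneously for all $t\le s+T$ such that $V\le N^C$ along the path up to time $t$.
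\end{enumerate}
Part (ii) still holds if $\jj$ is shifted at time $s$ by an $\mathscr F_s$-measurable integer of size $O(N^4)$.
\end{lemma}
\begin{proof}
We have $-\int f\LL f\,d\hat\nu=\frac12(p+q)\EE(f)\ge\frac14\EE(f)$. Part (i) follows from $\frac d{dt}\int f_t\log f_t\,d\nu\le2\int\sqrt{f_t}\,\LL\sqrt{f_t}\,d\nu$ and $-1\le\int f_t\log f_t\,d\nu\le\HH$.

For (ii), the total jump rate is $O(N^3)$. So outside negligible probability, the chain stays in the finite set $\mathcal S$ of states whose height at the origin is at most $N^5$ in absolute value. Kill it on leaving $\mathcal S$. By hypothesis, the Feynman-Kac evolution with potential $V/(4\e)$ is a contraction on $L^2(\mathcal S,\hat\nu)$. The law of $\jj_s$ on $E$ is at most $e^\HH\hat\nu$. Hence the expectation of $\exp(\int_s^tV/(4\e))$, on $E$ and the survival event, is at most $e^\HH\hat\nu(\mathcal S)\le N^6e^\HH$. Apply Markov's inequality. For the uniform statement, take a union bound over a polynomially fine grid of times.
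\end{proof}

\begin{lemma}\label{lem:can}
Let $B$ have $\ell\le N$ sites and $n=m\ell$ particles.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $m$ is bounded, then $\mathbf P_m(\eta(B)=n)\ge c(1+n)^{-1/2}$. So the canonical measure is at most $CN^{1/2}\mathbf P_m$. If $|m-\sigma_N|\le\sigma/2$, then $\mathbf P_{\sigma_N}(\eta(B)=n)\ge cN^{-1/2}e^{-C\ell(m-\sigma_N)^2}$.
\item There is a constant $\rho'$ with the following property. If $m>\rho'$, $I\subsetneq B$ and $a>0$, then the canonical probability of $\eta(I)\le\rho_{\max}|I|-a$ is at most $Ce^{-a}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For bounded $m$, the one-site law has variance $\asymp m$ and third absolute central moment $O(m)$. Its masses at $0$ and $1$ have product at least $cm$, so its characteristic function has modulus at most $e^{-cmt^2}$ on $[-\pi,\pi]$. Fourier inversion gives the local limit theorem as $n\to\infty$, uniformly in $m$. For bounded $n$ and $\ell\ge n$, count configurations with at most one particle per site. Only finitely many cases remain. The last claim follows by exponential tilting.

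(ii) Let $\mathcal Z_j(k)$ be the canonical partition function for $k$ particles on $j$ sites. The ratio $\mathcal Z_j(k-1)/\mathcal Z_j(k)$ is the canonical mean of $g(\eta_1)$, so it is $\asymp k/j$. The law of $\eta(I)$ is $\gamma(k)\propto\mathcal Z_{|I|}(k)\mathcal Z_{\ell-|I|}(n-k)$. For $k\le\rho_{\max}|I|$, we get $\gamma(k+1)/\gamma(k)\ge c(m-\rho_{\max})/(\rho_{\max}+1)$. This exceeds $e$ when $\rho'$ is large.
\end{proof}

Finally, we use \cite[Theorem 2.1]{DP}. Under the assumptions of Definition \ref{def:model}, it states that for every interval $B$ and every number of particles, the canonical measure on $B$ satisfies
\begin{equation}\label{eq:lsi}
\operatorname{Ent}(f^2)\le C|B|^2\DD_B(f),
\end{equation}
where $C$ depends only on $g$. Monotonicity of $g$ is not required there.

\begin{lemma}\label{lem:block}
Let $E_B$ depend only on the configuration in $B$. Suppose its canonical probability is at most $e^{-K}$ for every number of particles, where $K\ge\log^2N$. Then $\langle\mathbf 1_{E_B}\rangle_f\le CK^{-1}|B|^2\DD_B(f)+N^{-20}\langle1\rangle_f$.
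\end{lemma}
\begin{proof}
On each fiber, the entropy inequality gives $\frac K2\langle\mathbf 1_{E_B}\rangle_f\le\operatorname{Ent}(f^2)+\langle1\rangle_f\log(1+e^{-K/2})$. Apply \eqref{eq:lsi} and sum over fibers.
\end{proof}

\end{document}
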